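\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bN}{\mathbf N}
\newcommand{\BC}{\mathbb C}
\newcommand{\BN}{\mathbb N}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fkg}{\mathfrak g}
\newcommand{\fkh}{\mathfrak h}
\newcommand{\fkm}{\mathfrak m}
\newcommand{\fks}{\mathfrak s}
\newcommand{\fkt}{\mathfrak t}
\newcommand{\fkR}{\mathfrak R}
\newcommand{\fkZ}{\mathfrak Z}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\GL}{\mathrm{GL}}
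\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The center of the commutant of a reductive subgroup]{The center of the commutant of a reductive subgroup of a $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-adic groups, Bernstein center, branching laws, Gelfand--Tsetlin algebra}
\subjclass[2020]{22E50, 20C08, 11F70}

\begin{abstract}
Let $\bH\subset\bG$ be connected reductive groups over a non-archimedean local field $F$, and suppose that $\bH$ contains no isotropic simple factor of $\bG$. We determine the center of the commutant of $\bH(F)$ in the completed Hecke algebra of $\bG(F)$. It is the ring of regular functions on the set of pairs of cuspidal supports that occur in branching. We prove that this set is a union of connected components of the product of the two Bernstein varieties, once central characters are matched. This is the non-archimedean counterpart of a theorem of Knop on enveloping algebras. For general linear, unitary and special orthogonal groups we deduce that the Bernstein centers along the standard chain of subgroups generate a maximal commutative subalgebra of the completed Hecke algebra.
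\end{abstract}
\maketitle

\section*{Introduction}
Fix a non-archimedean local field $F$ of any characteristic. Bold letters denote connected reductive groups over $F$, and italic letters denote their groups of rational points.

Write $\fkR(G)$ for the category of smooth complex representations of $G$ and $\Omega(G)$ for the variety of cuspidal supports. Bernstein \cite{BD84} described the center $\fkZ(G)$ of $\fkR(G)$ in two ways. It is the ring $\CO(\Omega(G))$ of regular functions on $\Omega(G)$. It is also the algebra of conjugation invariant distributions $D$ on $G$ such that $D*f$ has compact support for all $f\in C_c^\infty(G)$. Given a subgroup $\bH\subset\bG$, we may ask for invariance under conjugation by $H$ only. We then get the \emph{commutant}
\[\CC(H,G)=\End_{H\times G}\big(C_c^\infty(G)\big),\]
which is the endomorphism algebra of the restriction functor $\fkR(G)\to\fkR(H)$. It acts on all the multiplicity spaces $\Hom_H(\pi,\tau)$ and is usually not commutative. Both $\fkZ(G)$ and $\fkZ(H)$ map to its center. Two questions arise: do they generate the center, and what relations hold between them?

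For complex reductive Lie algebras $\fkh\subset\fkg$, both questions were answered by Knop \cite[\S10]{Kn94}. If $\fkh$ contains no nonzero ideal of $\fkg$, the center of $U(\fkg)^{\fkh}$ is the tensor product of the centers of $U(\fkg)$ and $U(\fkh)$. This is an application of his theory of invariant differential operators, which has no direct meaning over $F$. Sakellaridis \cite{Sak08} proposed a non-archimedean counterpart of that theory for the unramified part of a spherical variety. Delorme, Harinck and Sakellaridis \cite{DHS21} constructed a ring of multipliers, in all Bernstein components, for a class of spherical varieties that includes the symmetric ones. Earlier, Bushnell and Henniart \cite{BH03} had identified the endomorphisms of the generic components of the Gelfand--Graev representation with the corresponding factors of $\fkZ(G)$. All of these works concern situations with finite multiplicities. The $\bH\times\bG$-variety $\bG$ is seldom spherical, and to our knowledge the two questions have remained open. We answer them here whenever $\bH$ contains no isotropic simple factor of $\bG$, and hence for all $\bH$ when $\bG$ is simply connected or adjoint (see Remark \ref{rem:product}).

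For this introduction, suppose also that $\bH$ contains no nontrivial split central torus of $\bG$. Call a point of $\Omega(H)\times\Omega(G)$ \emph{linked} if it is the pair of cuspidal supports of irreducible representations $\tau$ and $\pi$ with $\Hom_H(\pi,\tau)\neq0$. In Section \ref{sec:center} we show that if one point of a product $\Omega^\fkt\times\Omega^\fks$ of Bernstein components is linked, then all its points are linked (see Theorem \ref{thm:linked}). Thus a single nonzero group $\Ext^i_H(\pi,\tau)$, however degenerate $\pi$ and $\tau$ may be, forces
\[\Hom_H(i_P^G\sigma,\,i_Q^H\sigma')\neq0\]
for all cuspidal data $\sigma,\sigma'$ in the same inertial classes. It follows that being linked can be tested on types (see Corollary \ref{cor:types}). Our main result, Theorem \ref{thm:center}, is the isomorphism
\[\CZ(\CC(H,G))\simeq\prod_{(\fkt,\fks)\ \text{linked}}\fkZ^\fkt\otimes_\BC\fkZ^\fks .\]
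We prove it more generally for a chain of subgroups of any length.

The proof occupies Sections \ref{sec:orders}--\ref{sec:center}. The difficulty is that the components of $C_c^\infty(G)$ need not be finitely generated under $H\times G$, so that their endomorphisms could involve denominators. We show that they are nevertheless \emph{torsionless}: their elements are separated by linear maps to $\fkZ^\fkt\otimes\fkZ^\fks$. These maps come from integrating products of matrix coefficients over $H$. Such integrals were introduced for orthogonal groups by Ichino and Ikeda \cite{II10}, and their relation with the Plancherel formula is explained by Sakellaridis and Venkatesh \cite[\S6]{SV17}. The idea of continuing them away from tempered parameters appears in the work of M{\oe}glin and Waldspurger \cite{MW12} on the Gross--Prasad conjecture. In Section \ref{sec:integrals} we prove that, for a general pair, the integrals have a common denominator and detect every vector of Bernstein's projective generator.

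In Section \ref{sec:GT} we turn to classical groups. With the help of the multiplicity one theorems, we compute the whole commutant for the pairs $\GL_n\subset\GL_{n+1}$, $\mathrm U_n\subset\mathrm U_{n+1}$ and $\SO_n\subset\SO_{n+1}$. For example,
\[\CC(\GL_n(F),\GL_{n+1}(F))\simeq\CO\big(\Omega(\GL_n(F))\times\Omega(\GL_{n+1}(F))\big).\]
We also show that the Bernstein centers of the full chain generate a maximal commutative subalgebra (see Theorem \ref{thm:GT}). For the corresponding facts about enveloping algebras, see \cite{Kn90} and \cite{FO10}. The analogy has a limit: $U(\mathfrak{gl}_n)$ is free over its Gelfand--Tsetlin subalgebra \cite{Ov03}, whereas over $F$ even flatness fails for $\GL_2$ (see Section \ref{sec:example}).

\section{Bernstein centers and commutants}\label{sec:BC}
Let $q$ be the cardinality of the residue field of $F$ and $\varpi$ a uniformizer. We write $\CH(G)=C_c^\infty(G)$, and $e_K\in\CH(G)$ for the idempotent attached to a compact open subgroup $K$. Let ${}^0G$ be the subgroup generated by the compact subgroups of $G$, and put $X_\nr(G)=\Hom(G/{}^0G,\BC^\times)$. Normalized parabolic induction is denoted by $i_P^G$ and the contragredient of $\pi$ by $\tilde\pi$. If $\Omega$ is a disjoint union of affine varieties, $\CO(\Omega)$ is the product of their coordinate rings, and $\fkm_x$ is the ideal of functions vanishing at $x\in\Omega$. The set $\BN$ contains $0$.

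\subsection{The Bernstein variety}\label{sec:variety}
Let $\fks$ run over the inertial classes of cuspidal pairs of $G$. We have
\[\fkR(G)=\prod_\fks\fkR^\fks(G),\qquad \Omega(G)=\bigsqcup_\fks\Omega^\fks,\qquad \fkZ(G)=\prod_\fks\fkZ^\fks,\qquad \fkZ^\fks=\CO(\Omega^\fks).\]
Let $e_\fks$ be the unit of $\fkZ^\fks$. For each $\fks$, choose a parabolic subgroup $P$ with Levi factor $M$ and a unitary irreducible supercuspidal representation $\sigma$ of $M$ with $\fks=[M,\sigma]$. Put
\[T_\fks=X_\nr(M),\qquad \pi_\chi=i_P^G(\sigma\otimes\chi)\quad(\chi\in T_\fks),\qquad T(G)=\bigsqcup_\fks T_\fks .\]
By restricting functions to a special maximal compact subgroup, we realize all the $\pi_\chi$ on one space $E_\fks$ and all the $\tilde\pi_\chi$ on one space $\tilde E_\fks$. The regular sections $\chi\mapsto v(\chi)\in\pi_\chi$ form the representation
\[\Pi_\fks=E_\fks\otimes\CO(T_\fks)=i_P^G(\sigma\otimes\CO(T_\fks)).\]
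We use the following results of Bernstein (see \cite{BD84} and \cite[Chapter VI]{Ren10}).
\begin{enumerate}
\item[(B1)] The map $T_\fks\to\Omega^\fks$ is the quotient by a finite group $\Gamma_\fks$ of automorphisms of the variety $T_\fks$, and $\Gamma_\fks$ preserves the set of unitary characters. An element of $\fkZ(G)$ acts on $\pi_\chi$ by its value at the image of $\chi$.
\item[(B2)] $\Pi_\fks$ is a finitely generated projective generator of $\fkR^\fks(G)$.
\item[(B3)] There are compact open subgroups $K$ such that every irreducible object of $\fkR^\fks(G)$ has nonzero $K$-fixed vectors. We call them \emph{$\fks$-small}. For such a $K$, taking $K$-fixed vectors is an equivalence from $\fkR^\fks(G)$ to the category of modules over $\CH_K^\fks=e_\fks e_K\CH(G)e_K$. This algebra is a finite module over its center, which is $\fkZ^\fks$.
\item[(B4)] $\pi_\chi$ is irreducible for $\chi$ in a dense Zariski open subset of $T_\fks$.
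\end{enumerate}

\begin{lemma}\label{lem:general}
Let $K$ be $\fks$-small.
\begin{enumerate}
\item $\CH^\fks_K$ is torsion-free over $\fkZ^\fks$, and becomes a central simple algebra over the fraction field of $\fkZ^\fks$.
\item There is a nonzero $b_\fks\in\fkZ^\fks$ such that, if $\chi$ lies over a point $x$ with $b_\fks(x)\ne0$, then $\pi_\chi$ is irreducible and $\CH_K^\fks/\fkm_x\CH_K^\fks=\End_\BC(\pi_\chi^K)$.
\item If $\pi_\chi$ is irreducible and tempered, then $\chi$ is unitary.
\end{enumerate}
\end{lemma}
\begin{proof}
By (B2), $\CH_K^\fks$ acts faithfully on $\Pi_\fks^K$, so it is torsion-free. A nonzero two-sided ideal acts nontrivially on $\pi_\chi^K$ for $\chi$ in a dense open set. By (B4), two such ideals act nontrivially on a common simple module, so their product is nonzero. The localization of $\CH_K^\fks$ at the fraction field is thus a prime algebra of finite dimension over that field, and (B3) gives its center. This proves (1).

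By (1), $\CH_K^\fks$ is an Azumaya algebra over a dense open subset of $\Omega^\fks$. Together with (B4), this gives (2).

The Jacquet modules of $\pi_\chi$ along $P$ and along the opposite parabolic subgroup both have $\sigma\otimes\chi$ as a subquotient. If $\pi_\chi$ is tempered, Casselman's criterion \cite[Proposition III.2.2]{Wa03} places $\log|\chi|$ in two opposite pointed cones. Hence $|\chi|=1$.
\end{proof}

We fix $b_\fks$ and call $x\in\Omega^\fks$ \emph{general} if $b_\fks(x)\neq0$. In that case there is a unique irreducible representation $\pi_x$ with cuspidal support $x$, and every smooth representation killed by $\fkm_x$ is a direct sum of copies of $\pi_x$. In particular, (2) then holds for every $\fks$-small $K$.

\subsection{Commutant attached to a chain of subgroups}
The \emph{completed Hecke algebra} $\widehat\CH(G)$ is the algebra of linear endomorphisms of $\CH(G)$ that commute with right translations. Its elements are the convolutions $f\mapsto D*f$ by distributions $D$ with $D*\CH(G)\subset\CH(G)$. It is also the endomorphism algebra of the forgetful functor on $\fkR(G)$ (see \cite[\S1]{BD84}).

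Consider a chain of closed connected reductive $F$-subgroups
\[\vec\bG=(\bG_1\subset\bG_2\subset\dots\subset\bG_r=\bG).\]
Each $\fkZ(G_i)$ acts naturally on the smooth representations of $G$ and so maps to $\widehat\CH(G)$. For $i\le j$, the ring $\fkZ(G_j)$ acts by $G_i$-endomorphisms, so it commutes with $\fkZ(G_i)$.

\begin{definition}
$\CC(\vec G)$ is the subalgebra of $\widehat\CH(G)$ formed by the elements that commute with $G_1$ and with $\fkZ(G_i)$ for all $i$.
\end{definition}
For the chain $\bH\subset\bG$ this is the algebra $\CC(H,G)$ of the introduction. A smooth vector is killed by all but finitely many of the idempotents $e_{\fks_1}\cdots e_{\fks_r}$. We therefore have a homomorphism to the center,
\begin{equation}\label{eq:map}
\CO\big(\Omega(G_1)\times\dots\times\Omega(G_r)\big)=\prod_{\fks_1,\dots,\fks_r}\fkZ^{\fks_1}\otimes\dots\otimes\fkZ^{\fks_r}\longrightarrow\CZ(\CC(\vec G)).
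\end{equation}

Except in Remark \ref{rem:product}, all chains are subject to the following condition.
\begin{assumption}\label{ass}
For $1\le i<r$, the group $\bG_i$ contains no $F$-isotropic almost $F$-simple factor of the derived group of $\bG_{i+1}$.
\end{assumption}

Let $\bA_i$ be the largest $F$-split torus in $\bG_i$ that is central in $\bG_{i+1}$. A point of $\Omega(G_i)$ or of $\Omega(G_{i+1})$ has a central character, which we can restrict to $A_i$. Let $\Omega(\vec G)\subset\prod_i\Omega(G_i)$ be the reduced closed subvariety of points $(x_1,\dots,x_r)$ such that $x_i$ and $x_{i+1}$ give the same character of $A_i$ for all $i<r$. Let $T(\vec G)$ be its preimage in $\prod_iT(G_i)$. A point of $T(\vec G)$ is \emph{unitary}, and a point of $\Omega(\vec G)$ is \emph{general}, if all its coordinates are.

\begin{lemma}\label{lem:components}
Let $C\subset\prod_iT_{\fks_i}$ be a connected component of $T(\vec G)$.
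\begin{enumerate}
\item $C$ is the translate of a subtorus by a unitary point, and it maps onto each $T_{\fks_i}$.
\item The image $Y$ of $C$ is a connected component of $\Omega(\vec G)$. The ring $\CO(Y)$ is a normal domain over which $\CO(C)$ is finite. The components of $T(\vec G)$ over $Y$ form one orbit of $\prod_i\Gamma_{\fks_i}$.
\end{enumerate}
In particular, the unitary points are Zariski dense in $C$, and the general points form a dense open subset of $Y$.
\end{lemma}
\begin{proof}
The set $T(\vec G)\cap\prod_iT_{\fks_i}$ is the fiber over a unitary point of the homomorphism
\[\prod_iT_{\fks_i}\longrightarrow\prod_{i<r}X_\nr(A_i),\qquad(\chi_i)\longmapsto(\chi_i|_{A_i}\cdot\chi_{i+1}^{-1}|_{A_i}).\]
Its components are cosets of the identity component of the kernel. The path $c|c|^{-t}$, $0\le t\le1$, joins any point $c$ of the fiber to a unitary one. Both $T_{\fks_i}$ and $T_{\fks_{i+1}}$ map onto $X_\nr(A_i)$. So the kernel maps onto each $T_{\fks_i}$, and then so does its identity component. This proves (1). By (B1), $\Omega(\vec G)\cap\prod_i\Omega^{\fks_i}$ is the quotient of this smooth fiber by the finite group $\prod_i\Gamma_{\fks_i}$, and (2) follows.
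\end{proof}

\section{Some algebra}\label{sec:orders}
A module $V$ over a domain $R$ is called \emph{torsionless} if for each nonzero $v\in V$ there is an $R$-linear map $\ell\colon V\to R$ with $\ell(v)\ne0$. A torsionless module is torsion-free, and the converse holds for finitely generated modules. The next lemma fails for torsion-free modules in general, as the localizations of $R$ show.

\begin{lemma}\label{lem:algebra}
Let $Y$ be a normal irreducible complex affine variety, $R=\CO(Y)$, and $\Bbbk$ the fraction field of $R$. Let $\CA$ be a finite $R$-algebra such that $\CA_\Bbbk=\CA\otimes_R\Bbbk$ is central simple of dimension $n^2$. Let $V$ be a nonzero $\CA$-module that is torsionless over $R$. Put $\CE=\End_\CA(V)$ and write $\dim_\Bbbk V_\Bbbk=mn$ with $m\in\{1,2,\dots,\infty\}$.
\begin{enumerate}
\item The center of $\CE$ is $R$.
\item For each integer $k\le m$, we have $\dim_\BC V/\fkm_yV\ge kn$ for $y$ in a dense open subset of $Y$.
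\item If $m<\infty$, then $V$ and $\CE$ are finite $R$-modules, and $\CE$ has rank $m^2$.
\item $\CE=R$ if and only if $m=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a nonzero $R$-linear map $\ell\colon V\to R$. Consider the $\CA$-linear map
\[V\longrightarrow\Hom_R(\CA,R),\qquad v\longmapsto(a\mapsto\ell(av)).\]
Its image $Q$ is nonzero, torsion-free and finite over $R$. Hence $\Hom_\CA(Q,V)\otimes_R\Bbbk=\Hom_{\CA_\Bbbk}(Q_\Bbbk,V_\Bbbk)$, and so every endomorphism of $V_\Bbbk$ that factors through $V_\Bbbk\to Q_\Bbbk$ lies in $\CE_\Bbbk$.

Let $W$ be the simple $\CA_\Bbbk$-module and $\Delta$ its endomorphism algebra, whose center is $\Bbbk$. Choose a surjection $p\colon V_\Bbbk\to W$ that factors through $Q_\Bbbk$, and an $\CA_\Bbbk$-linear section $s$ of $p$. Let $z$ be central in $\CE$ and put $\lambda=pzs\in\Delta$. For every $\CA_\Bbbk$-linear map $\psi\colon W\to V_\Bbbk$ we have $\psi p\in\CE_\Bbbk$, and therefore
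\[z\psi=z(\psi p)s=(\psi p)zs=\psi\lambda.\]
Taking $\psi=sd$ with $d\in\Delta$ and applying $p$, we find $\lambda d=d\lambda$. So $\lambda\in\Bbbk$. The images of the maps $\psi$ span $V_\Bbbk$, hence $z$ is multiplication by $\lambda$. Now $\lambda$ preserves the nonzero ideal $\ell(V)$ of $R$. It is thus integral over $R$, and lies in $R$.

(2) Let $v_1,\dots,v_{kn}\in V$ be linearly independent over $R$. No nontrivial combination of them is killed by all linear forms. So there are $\ell_1,\dots,\ell_{kn}\colon V\to R$ with $\det(\ell_i(v_j))\ne0$. The $v_j$ remain independent in $V/\fkm_yV$ wherever this determinant is nonzero.

(3) For $k=m$, the forms $\ell_i$ embed $V$ in $R^{mn}$. So $V$ and $\CE$ are finite over $R$, and $\CE_\Bbbk=\End_{\CA_\Bbbk}(V_\Bbbk)$ has dimension $m^2$.

(4) If $m=1$, then $\CE\subset\Bbbk$ is commutative, so $\CE=R$ by (1). If $\CE=R$, then all the maps $\psi p$ are scalars. This forces $sp=1$ and $\Delta=\Bbbk$, so that $\dim V_\Bbbk=\dim W=n$.
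\end{proof}

\section{Some results on integrals of matrix coefficients}\label{sec:integrals}
In this section the chain is a pair $\bH\subset\bG$, and $\bA=\bA_1$. We use the letters $\fks,\chi,\pi_\chi$ for $G$ and $\fkt,\eta,\tau_\eta$ for $H$. For a unitary point $c=(\eta,\chi)$ of $T(H,G)$ and vectors $v\in E_\fks$, $\tilde v\in\tilde E_\fks$, $w\in E_\fkt$, $\tilde w\in\tilde E_\fkt$, we study
\begin{equation}\label{eq:L}
\CL_c(v,\tilde v,w,\tilde w)=\int_{H/A}\langle\pi_\chi(h)v,\tilde v\rangle\,\langle w,\tilde\tau_\eta(h)\tilde w\rangle\,dh .
\end{equation}

\subsection{Weights}
For an $F$-cocharacter $\lambda$ of $\bG$, let $\fkg=\bigoplus_k\fkg_k$ be the weight decomposition of the Lie algebra, and put
\[\rho_G(\lambda)=\tfrac12\sum_{k>0}k\dim\fkg_k=\tfrac14\sum_{k\in\BZ}|k|\dim\fkg_k.\]
Let $P_\lambda=M_\lambda U_\lambda$ be the parabolic subgroup whose unipotent radical has Lie algebra $\bigoplus_{k>0}\fkg_k$. Its modulus character takes the value $q^{-2\rho_G(\lambda)}$ at $\lambda(\varpi)$. Fix a maximal $F$-split torus $\bS$ of $\bH$.

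\begin{lemma}\label{lem:weights}
The function $\rho_G-\rho_H$ on $X_*(\bS)$ is the restriction of a norm on the quotient $(X_*(\bS)/X_*(\bA))\otimes\BR$.
\end{lemma}
\begin{proof}
We have $(\rho_G-\rho_H)(\lambda)=\frac14\sum_\alpha|\langle\alpha,\lambda\rangle|$, where $\alpha$ runs over the weights of $\bS$ in $\fkg/\fkh$. This is a seminorm whose kernel is a rational subspace containing $X_*(\bA)$. Let $\lambda\in X_*(\bS)$ lie in the kernel. The unipotent groups attached to $\pm\lambda$ in $\bH$ and in $\bG$ are smooth, connected and of the same dimension, so they coincide. The subgroup of $\bH$ that they generate is normalized by the centralizer of $\lambda$ in $\bG$, hence is normal in $\bG$. If it were nontrivial, it would contain an isotropic simple factor. By Assumption \ref{ass} it is trivial. So $\lambda$ is central in $\bG$, that is, $\lambda\in X_*(\bA)$.
\end{proof}

\subsection{A recurrence for matrix coefficients}
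The following lemma holds for any connected reductive group, and we will apply it to $\bG\times\bH$.

\begin{lemma}\label{lem:recurrence}
Fix $\fks$. To each $F$-cocharacter $\lambda$ of $\bG$ one can attach a polynomial
\[p_\lambda(t)=\prod_j(1-\xi_jt),\qquad \xi_j\in\CO(T_\fks),\quad|\xi_j(\chi)|=q^{-\rho_G(\lambda)}\text{ for unitary }\chi,\]
with the following property. Let $\lambda_1,\dots,\lambda_k$ lie in one closed Weyl chamber of a maximal split torus, and put $a_i=\lambda_i(\varpi)$. Then, for all regular sections $v$ of $\pi_\chi$ and $\tilde v$ of $\tilde\pi_\chi$, the formal series
\[\prod_{i=1}^kp_{\lambda_i}(t_i)\cdot\sum_{n\in\BN^k}\big\langle\pi_\chi(a_1^{n_1}\cdots a_k^{n_k})v(\chi),\tilde v(\chi)\big\rangle\,t_1^{n_1}\cdots t_k^{n_k}\]
is a polynomial with coefficients in $\CO(T_\fks)$.
\end{lemma}
\begin{proof}
Put $a=\lambda(\varpi)$. By the geometric lemma \cite[\S2.12]{BZ77}, the space of coinvariants $(\Pi_\fks)_{U_\lambda}$ has a finite filtration by $\CO(T_\fks)[M_\lambda]$-modules of the following kind. Up to the square root of the modulus character, each graded piece is parabolically induced from a conjugate ${}^g(\sigma\otimes\CO(T_\fks))$ with $gMg^{-1}\subset M_\lambda$. The element $a$ is central in $M_\lambda$, and it acts on this piece by the function
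\[\xi(\chi)=q^{-\rho_G(\lambda)}\,\omega_\sigma(g^{-1}ag)\,\chi(g^{-1}ag),\]
where $\omega_\sigma$ is the central character of $\sigma$. We take the $\xi_j$ to be these functions. Then $\prod_j(a-\xi_j)$ kills $(\Pi_\fks)_{U_\lambda}$.

Choose a compact open subgroup $K$ that fixes $v$ and $\tilde v$ and has an Iwahori factorization with respect to all parabolic subgroups that are standard for the given chamber \cite[Proposition 1.4.4]{Cas}. Let $B_i$ be the operator $e_Ka_ie_K$ on $\Pi_\fks^K$. We recall three facts from \cite[\S4.1]{Cas}:
\begin{itemize}
\item the $B_i$ commute, and $e_Ka_1^{n_1}\cdots a_k^{n_k}e_K$ acts as $B_1^{n_1}\cdots B_k^{n_k}$;
\item the projection $\Pi_\fks^K\to(\Pi_\fks)_{U_{\lambda_i}}$ carries $B_i$ to $a_i$;
\item each vector in the kernel of this projection is killed by a power of $B_i$.
\end{itemize}
As $\Pi_\fks^K$ is a noetherian $\CO(T_\fks)$-module, it follows that $B_i^N\prod_j(B_i-\xi_j)=0$ for large $N$, where the $\xi_j$ are those attached to $\lambda_i$. This says that $p_{\lambda_i}(t)\sum_nB_i^nt^n$ is a polynomial in $t$. Now multiply these $k$ polynomials, apply the product to $v$, and pair with $\tilde v$.
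\end{proof}

The integer $N$ depends on the vectors, but the polynomials $p_\lambda$ do not.

\subsection{An integration formula}
Choose a complement $\Lambda$ of $X_*(\bA)$ in $X_*(\bS)$. A sequence $\underline\lambda=(\lambda_1,\dots,\lambda_k)$, $k\ge0$, of nonzero elements of $\Lambda$ is \emph{coherent} if no weight of $\bS$ in $\fkg$ is positive on one $\lambda_i$ and negative on another. For $n\in\BN^k$, put
\[a_{\underline\lambda}(n)=\prod_i\lambda_i(\varpi)^{n_i},\qquad\theta_{\underline\lambda}(n)=\prod_iq^{2n_i\rho_H(\lambda_i)}.\]

\begin{lemma}\label{lem:integration}
There are a compact open subgroup $I$ of $H/A$ and a finite family $\CD$ of triples $(\kappa,g,\underline\lambda)$, with $\kappa>0$, $g\in H$ and $\underline\lambda$ coherent, such that
\[\int_{H/A}\phi(h)\,dh=\sum_{(\kappa,g,\underline\lambda)\in\CD}\kappa\sum_n\theta_{\underline\lambda}(n)\int_{I\times I}\phi\big(u\,a_{\underline\lambda}(n)\,g\,u'\big)\,du\,du'\]
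for every locally constant function $\phi$ that is nonnegative or integrable.
\end{lemma}
\begin{proof}
Since $\bA$ is split, $H/A=(\bH/\bA)(F)$. Let $I$ be the Iwahori subgroup of this group attached to an alcove $\mathfrak a$ in the apartment of $\bS/\bA$. The double cosets of $I$ are indexed by the Iwahori--Weyl group \cite[Proposition 8]{HR08}, in which $\Lambda$ has finite index. So they are the sets $I\lambda(\varpi)g_0I$, where $\lambda\in\Lambda$ and $g_0$ runs over a finite set.

The index $[IwI:I]$ is a product over the walls separating $\mathfrak a$ from $w\mathfrak a$, and the factor attached to a wall depends only on its orbit under the Iwahori--Weyl group \cite[\S3.3.1]{Ti79}. The walls fall into finitely many $\Lambda$-orbits, each an arithmetic progression of parallel hyperplanes. For fixed $g_0$, the number of walls in one orbit that separate $\mathfrak a$ from $\lambda(\varpi)g_0\mathfrak a$ is $|l(\lambda)|$, for an affine function $l\colon\Lambda\to\BZ$.

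Partition $\Lambda$ according to the signs of these functions $l$ and of the weights of $\bS$ in $\fkg$. Each part is the set of lattice points of a rational polyhedron. By \cite{ES69}, such a set is a finite disjoint union of sets $\lambda_0+\BN\lambda_1+\dots+\BN\lambda_k$ with $\lambda_1,\dots,\lambda_k$ linearly independent. Each weight has constant sign on this last set, so $(\lambda_1,\dots,\lambda_k)$ is coherent. Each $l$ has constant sign on it as well. Hence, with $g=\lambda_0(\varpi)g_0$,
\[\vol\big(Ia_{\underline\lambda}(n)gI\big)=\kappa\,\theta_1^{n_1}\cdots\theta_k^{n_k}\]
for positive constants $\kappa$ and $\theta_i$. The ratio of $\vol(I\lambda(\varpi)g_0I)$ to $q^{2\rho_H(\lambda)}$ is bounded above and below by positive constants \cite[\S I.1]{Wa03}, so $\theta_i=q^{2\rho_H(\lambda_i)}$. Summing over the double cosets, with the probability measure on $I\times I$, gives the formula.
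\end{proof}

\subsection{Regular families of intertwining operators}
\begin{proposition}\label{prop:regular}
Let $C\subset T_\fkt\times T_\fks$ be a connected component of $T(H,G)$. The integral \eqref{eq:L} converges absolutely at the unitary points of $C$. There is a function $d\in\CO(C)$, vanishing at no unitary point, such that $c\mapsto d(c)\CL_c(v,\tilde v,w,\tilde w)$ extends to a regular function on $C$ for all $v,\tilde v,w,\tilde w$.
\end{proposition}
\begin{proof}
The representations $\pi_\chi\boxtimes\tilde\tau_\eta$ of $G\times H$ form a family of the kind considered in Section \ref{sec:variety}. The integrand of \eqref{eq:L} is the restriction to the diagonal of a matrix coefficient of this family. It is invariant on both sides under an open subgroup that does not depend on $c$. So, when we apply Lemma \ref{lem:integration}, the integral over $I\times I$ becomes a finite sum. It follows that $\CL_c$ is a finite linear combination, with coefficients independent of $c$, of series
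\[\sum_n\big\langle(\pi_\chi\boxtimes\tilde\tau_\eta)(a_{\underline\lambda}(n))\,u,\tilde u\big\rangle\,t_1^{n_1}\cdots t_k^{n_k}\qquad\text{evaluated at }t_i=q^{2\rho_H(\lambda_i)}.\]
Here $u,\tilde u$ are regular sections and $\underline\lambda$ occurs in $\CD$.

View the $\lambda_i$ as cocharacters of $\bG\times\bH$, and choose a maximal split torus of this group containing the diagonal copy of $\bS$. Its roots restrict to weights of $\bS$ in $\fkg$. By coherence, a closed Weyl chamber that contains $\sum_i\lambda_i$ contains each $\lambda_i$. So Lemma \ref{lem:recurrence} applies, and the series is a polynomial divided by $\prod_ip_{\lambda_i}(t_i)$. At a unitary point, each factor $1-\xi t_i$ of $p_{\lambda_i}(t_i)$ satisfies
\[|\xi t_i|=q^{-\rho_G(\lambda_i)-\rho_H(\lambda_i)+2\rho_H(\lambda_i)}<1\]
by Lemma \ref{lem:weights}. Hence the series, and with them the integral, converge absolutely. We can take for $d$ the product of the functions $p_{\lambda_i}(q^{2\rho_H(\lambda_i)})$ over all triples in $\CD$ and all $i$.
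\end{proof}

\begin{definition}
A \emph{regular family} on $C$ is a collection of maps $\Phi_c\in\Hom_H(\pi_\chi,\tau_\eta)$, for $c=(\eta,\chi)\in C$, such that $c\mapsto\Phi_c(v)$ lies in $E_\fkt\otimes\CO(C)$ for every $v\in E_\fks$.
\end{definition}

For fixed $\tilde v$ and $w$, the formula
\begin{equation}\label{eq:family}
\langle\Phi_c(v),\tilde w\rangle=d(c)\,\CL_c(v,\tilde v,w,\tilde w)
\end{equation}
defines a regular family. Indeed, the right side is an $H$-invariant pairing of $v$ with $\tilde w$ at the unitary points, and therefore at all points. If $K'\subset H$ is a small compact open subgroup fixing $v$, it follows that $\Phi_c(v)$ lies in the finite dimensional space $E_\fkt^{K'}$ for all $c$.

\subsection{The integrals detect every vector}
\begin{proposition}\label{prop:separation}
Let $v\in\Pi_\fks$ be nonzero. There are a unitary point $c=(\eta,\chi)$ of $T(H,G)$ and vectors $\tilde v,w,\tilde w$ such that $\CL_c(v(\chi),\tilde v,w,\tilde w)\ne0$.
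\end{proposition}
\begin{proof}
Choose $\fkt$ with $e_\fkt v\ne0$ and put $b=b_\fkt$. We claim that $bv\ne0$. By (B2), $\Pi_\fks$ embeds in a finite sum of copies of $\CH(G)$. The $H$-maps $\CH(G)\to\CH(H)$ given by $f\mapsto(h\mapsto f(hg))$, $g\in G$, have no common kernel. Finally, $e_\fkt\CH(H)$ is the union of the algebras $\CH^\fkt_K$, so it is torsion-free over $\fkZ^\fkt$ by Lemma \ref{lem:general}. The claim follows.

Choose a unitary $\chi$ with $b\cdot v(\chi)\neq0$, and then $\tilde v$ such that the function
\[\phi(h)=\langle\pi_\chi(h)\,b\cdot v(\chi),\tilde v\rangle\qquad(h\in H)\]
is nonzero at $1$. Write $H=\bigcup_\lambda\mathcal K\lambda(\varpi)\mathcal K$, with $\mathcal K$ a compact set and $\lambda\in X_*(\bS)$. Since $\pi_\chi$ is tempered, the estimate \cite[Lemme II.1.1]{Wa03} for the Harish-Chandra function of $G$ gives
\begin{equation}\label{eq:bound}
|\phi(h)|\ll q^{-\rho_G(\lambda)}(1+\|\lambda\|)^N\qquad\big(h\in\mathcal K\lambda(\varpi)\mathcal K\big)
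\end{equation}
for some $N$. By the same lemma, the Harish-Chandra function of $H$ is $\gg q^{-\rho_H(\lambda)}$ on this set. If $h\in{}^0H$, then $\lambda$ is within bounded distance of the span of the coroots of $\bH$, and this span meets $X_*(\bA)\otimes\BR$ trivially. So Lemma \ref{lem:weights} shows that $\phi\cdot1_{{}^0H}$ is a nonzero element of the Harish-Chandra Schwartz space of $H$.

By the Plancherel theorem \cite[Th\'eor\`eme VIII.1.1]{Wa03}, a nonzero Schwartz function acts nontrivially in some irreducible tempered representation. Hence there are an irreducible tempered representation $\tau$ of $H$ and vectors $w,\tilde w$ with
\[\int_{{}^0H}\phi(h)\langle w,\tilde\tau(h)\tilde w\rangle\,dh\ne0.\]
The central characters of $\pi_\chi$ and $\tau$ then agree on $A\cap{}^0H$. After twisting $\tau$ by a unitary unramified character, we may assume that they agree on $A$. The integrand is now a function on $H/A$. It is integrable there, by \eqref{eq:bound}, the analogous bound for $\tau$, and Lemmas \ref{lem:weights} and \ref{lem:integration}. Its integrals over the cosets of ${}^0HA/A$ form a nonzero summable function on the discrete abelian group $H/{}^0HA$, and this function has a nonzero Fourier transform. So, after twisting $\tau$ by a unitary character of that group, we have
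\[\int_{H/A}\phi(h)\langle w,\tilde\tau(h)\tilde w\rangle\,dh\ne0.\]

Keep $\tilde v$ and $w$ fixed and let the other two vectors vary. The same integral then defines an $H$-map $\Phi\colon\pi_\chi\to\tau$ with $b\cdot\Phi(v(\chi))=\Phi(b\cdot v(\chi))\ne0$. In particular $b$ does not kill $\tau$. By Lemma \ref{lem:general}, $\tau\simeq\tau_\eta$ for a unitary $\eta\in T_\fkt$. As $\Phi(v(\chi))\neq0$, the point $(\eta,\chi)$ has the required property.
\end{proof}

\section{Linked cuspidal supports and the center of the commutant}\label{sec:center}
\subsection{Decomposition of the Hecke algebra}
We return to a chain $\vec\bG$ of arbitrary length.

\begin{theorem}\label{thm:torsionless}
The homomorphism \eqref{eq:map} factors through $\CO(\Omega(\vec G))$. For a connected component $Y$ of $\Omega(\vec G)$, let $e_Y$ be the corresponding idempotent and put $\CH_Y=e_Y\CH(G)$. Then $\CH(G)=\bigoplus_Y\CH_Y$, and $\CH_Y$ is a torsionless $\CO(Y)$-module.
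\end{theorem}
\begin{proof}
Let $f\in\CH(G)$ be nonzero. It is enough to find a component $Y$ and a map $\ell\colon\CH(G)\to\CO(Y)$ that is linear over every $\fkZ(G_i)$ and satisfies $\ell(f)\neq0$.

For $j=r,r-1,\dots,1$ we construct a component $C_j\subset\prod_{i\ge j}T_{\fks_i}$ of $T(G_j,\dots,G_r)$ and a map
\[\Psi_j\colon\CH(G)\longrightarrow E_{\fks_j}\otimes\CO(C_j)=\Pi_{\fks_j}\otimes_{\CO(T_{\fks_j})}\CO(C_j)\]
that is $G_j$-equivariant, is linear over $\fkZ(G_i)$ for $i\ge j$, and does not kill $f$. Here $\fkZ(G_i)$ acts on the target through $C_j\to\Omega(G_i)$.

By (B2) there are $\fks_r$ and $v_0\in\Pi_{\fks_r}$ with $fv_0\ne0$. Take $C_r=T_{\fks_r}$ and $\Psi_r(f')=f'v_0$. Now suppose that $\Psi_j$ is given and $j>1$. By Lemma \ref{lem:components}, the map $C_j\to T_{\fks_j}$ is a surjective homomorphism of tori up to translation. So $\CO(C_j)$ has a basis $(\beta_k)$ over $\CO(T_{\fks_j})$. Write $\Psi_j(f)=\sum_kv_k\otimes\beta_k$ with $v_k\in\Pi_{\fks_j}$ not all zero. Apply Proposition \ref{prop:separation} and \eqref{eq:family} to the pair $\bG_{j-1}\subset\bG_j$. We get a regular family $\Phi$ on a component $C\subset T_{\fks_{j-1}}\times T_{\fks_j}$ such that some $\Phi(v_k)$ is not identically zero. Then
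\[\Phi\Psi_j(f)=\sum_k\Phi(v_k)\otimes\beta_k\ \in\ E_{\fks_{j-1}}\otimes\CO(C)\otimes_{\CO(T_{\fks_j})}\CO(C_j)\]
is nonzero. The fiber product $C\times_{T_{\fks_j}}C_j$ is smooth, and it is a union of components of $T(G_{j-1},\dots,G_r)$. Let $C_{j-1}$ be one of them on which $\Phi\Psi_j(f)$ is nonzero, and let $\Psi_{j-1}$ be the restriction of $\Phi\Psi_j$ to it. This map is $G_{j-1}$-equivariant, hence $\fkZ(G_{j-1})$-linear. It inherits linearity over the other centers from $\Psi_j$.

Pairing $\Psi_1$ with a suitable vector of $\tilde E_{\fks_1}$ gives a map $\CH(G)\to\CO(C_1)$ that does not kill $f$. Let $Y$ be the image of $C_1$. The $\CO(Y)$-module $\CO(C_1)$ is finite and torsion-free, hence torsionless. Composing with a suitable linear form on it, we obtain $\ell$.
\end{proof}

\subsection{Linked cuspidal supports}
\begin{definition}
A point $(x',x)\in\Omega(H)\times\Omega(G)$ is \emph{linked} if there are irreducible representations $\tau$ of $H$ and $\pi$ of $G$, with cuspidal supports $x'$ and $x$, such that $\Hom_H(\pi,\tau)\ne0$. For a chain, $\Omega^\lk(\vec G)$ is the set of $(x_1,\dots,x_r)$ such that every $(x_i,x_{i+1})$ is linked.
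\end{definition}

\begin{theorem}\label{thm:linked}
For $y=(x',x)\in\Omega(H)\times\Omega(G)$, the following conditions are equivalent:
\begin{enumerate}
\item $y$ is linked;
\item $\Ext^i_H(\pi,\tau)\neq0$ for some $i\ge0$ and some irreducible $\tau,\pi$ with cuspidal supports $x',x$;
\item $y$ lies on a component $Y$ of $\Omega(H,G)$ with $\CH_Y\ne0$;
\item $\Hom_H(i_P^G\sigma,i_Q^H\sigma')\neq0$ for all cuspidal pairs $(M,\sigma)\in x$ and $(L,\sigma')\in x'$, and all parabolic subgroups $P$ and $Q$ with Levi factors $M$ and $L$.
\end{enumerate}
Consequently, for every chain, $\Omega^\lk(\vec G)$ is a union of connected components of $\Omega(\vec G)$.
\end{theorem}
\begin{proof}
The implication $(1)\Rightarrow(2)$ is trivial. The implication $(4)\Rightarrow(1)$ follows by passing to irreducible subquotients, since both representations have finite length. Let $y\in\Omega^\fkt\times\Omega^\fks$.

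$(2)\Rightarrow(3)$. The ring $\fkZ^\fkt\otimes\fkZ^\fks$ acts on $e_\fkt\pi$ by $H$-endomorphisms. It acts on $\Ext_H^i(e_\fkt\pi,\tau)=\Ext^i_H(\pi,\tau)$ by evaluation at $y$, because $\fkZ(H)$ acts in the same way through either variable. An element that kills $\CH(G)$ kills $\pi$, and so it vanishes at $y$. By Theorem \ref{thm:torsionless}, the common zeros of these elements are the components $Y\subset\Omega^\fkt\times\Omega^\fks$ with $\CH_Y\ne0$.

$(3)\Rightarrow(4)$. Condition (3) does not involve the choices made in Section \ref{sec:variety}. So we may assume that $i_P^G\sigma=\pi_\chi$ and $i_Q^H\sigma'=\tau_\eta$ for a point $c=(\eta,\chi)$ of a component $C$ over $Y$. By (B2), $e_Y\Pi_\fks\ne0$. Apply Proposition \ref{prop:separation} to a nonzero vector in it. The resulting unitary point $c'$ lies over $Y$, since the $H$-map given by $\CL_{c'}$ does not kill the image of $e_Y$. By Proposition \ref{prop:regular}, we can move $c'$ among the unitary points of its component so that $\CL_{c'}$ stays nonzero and the image of $c'$ in $Y$ is general. By Lemma \ref{lem:components}, $c'$ has a conjugate $c''\in C$ under $\Gamma_\fkt\times\Gamma_\fks$. The point $c''$ is unitary and defines the same two irreducible representations as $c'$, so $\CL_{c''}\ne0$. Thus \eqref{eq:family} gives a nonzero regular family $\Phi$ on $C$.

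Choose a holomorphic arc $t\mapsto c(t)$ in $C$, with $c(0)=c$, along which $\Phi$ is not identically zero. Let $k$ be the least order of vanishing at $t=0$ of the functions $\Phi_{c(t)}(v)$, $v\in E_\fks$. Then $\lim_{t\to0}t^{-k}\Phi_{c(t)}$ is a nonzero element of $\Hom_H(\pi_\chi,\tau_\eta)$.
\end{proof}

\begin{corollary}\label{cor:types}
Suppose that $\bA$ is trivial. Let $(J,\mu)$ be an $\fks$-type in $G$ and $(J',\mu')$ a $\fkt$-type in $H$, in the sense of \cite{BK98}. If
\[\Hom_{J'\cap gJg^{-1}}(\mu',{}^g\mu)\neq0\quad\text{for some }g\in G,\]
then every point of $\Omega^\fkt\times\Omega^\fks$ is linked. Otherwise none is.
\end{corollary}
\begin{proof}
Here $Y=\Omega^\fkt\times\Omega^\fks$ is a component of $\Omega(H,G)$. The representation $\ind_J^G\mu$ generates $\fkR^\fks(G)$. So $\CH_Y\neq0$ if and only if $e_\fkt\ind_J^G\mu\ne0$, that is, if and only if $\mu'$ occurs in $\ind_J^G\mu$. Mackey's formula turns this into the stated condition.
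\end{proof}

For constructions of types, see \cite{KY17,Fin21} in the tame case and the recent preprint \cite{Types} in general. We do not use types in what follows.

\subsection{Center of the commutant}\label{sec:main}
We have $\CC(\vec G)=\prod_Y\CC_Y$, where $\CC_Y$ is the algebra of $\CO(Y)$-linear $G_1\times G$-endomorphisms of $\CH_Y$. Fix a component $Y\subset\prod_i\Omega^{\fks_i}$, an $\fks_1$-small subgroup $K_1\subset G_1$, and an $\fks_r$-small subgroup $K\subset G$. Put
\[V_Y=e_{K_1}\CH_Ye_K,\qquad\CA_Y=\big(\CH_{K_1}^{\fks_1}\otimes(\CH_K^{\fks_r})^{\mathrm{op}}\big)\otimes_{\fkZ^{\fks_1}\otimes\fkZ^{\fks_r}}\CO(Y).\]
By (B3), $V_Y$ vanishes only if $\CH_Y$ does, and
\begin{equation}\label{eq:morita}
\CC_Y=\End_{\CA_Y}(V_Y).
\end{equation}
The variety $Y$ maps onto $\Omega^{\fks_1}$ and onto $\Omega^{\fks_r}$. By Lemma \ref{lem:general}, $\CA_Y$ therefore becomes a tensor product of two central simple algebras over the function field of $Y$. Its degree is $n=\dim\pi_{x_1}^{K_1}\cdot\dim\pi_{x_r}^K$, for any general point $y=(x_1,\dots,x_r)$ of $Y$. In view of Lemma \ref{lem:components} and Theorem \ref{thm:torsionless}, Lemma \ref{lem:algebra} applies to $V_Y$ whenever it is nonzero.

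For general $y$, put
\[m(y)=\prod_{i<r}\dim\Hom_{G_i}(\pi_{x_{i+1}},\pi_{x_i})\in\BN\cup\{\infty\},\qquad\text{with }0\cdot\infty=0 .\]

\begin{lemma}\label{lem:fiber}
If $y\in Y$ is general, then $\dim V_Y/\fkm_yV_Y=n\cdot m(y)$.
\end{lemma}
\begin{proof}
The space in question consists of the $K_1$-fixed vectors in the quotient of $\CH(G)e_K$ by the ideals $\fkm_{x_r},\dots,\fkm_{x_1}$. We divide by these one at a time. The quotient by $\fkm_{x_r}$ is a sum of $\dim\pi_{x_r}^K$ copies of $\pi_{x_r}$, by Lemma \ref{lem:general}. Next, $\pi_{x_{i+1}}/\fkm_{x_i}\pi_{x_{i+1}}$ is a direct sum of copies of $\pi_{x_i}$. The number of copies, as an element of $\BN\cup\{\infty\}$, is $\dim\Hom_{G_i}(\pi_{x_{i+1}},\pi_{x_i})$. At the end we have $m(y)\dim\pi_{x_r}^K$ copies of $\pi_{x_1}$.
\end{proof}

\begin{theorem}\label{thm:center}
Let $\vec\bG$ be a chain satisfying Assumption \ref{ass}. The homomorphism \eqref{eq:map} induces an isomorphism
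\[\CO\big(\Omega^\lk(\vec G)\big)\xrightarrow{\ \sim\ }\CZ\big(\CC(\vec G)\big).\]
In particular, for a pair $\bH\subset\bG$ with $\bA$ trivial, $\CZ(\CC(H,G))$ is the product of the rings $\fkZ^\fkt\otimes\fkZ^\fks$ over those $(\fkt,\fks)$ for which $\Omega^\fkt\times\Omega^\fks$ contains a linked point.
\end{theorem}
\begin{proof}
If $V_Y\ne0$, then $\CZ(\CC_Y)=\CO(Y)$ by \eqref{eq:morita} and Lemma \ref{lem:algebra}(1). If $V_Y=0$, then $\CC_Y=0$. It remains to see that $V_Y\neq0$ exactly when $Y\subset\Omega^\lk(\vec G)$.

A general point $y$ belongs to $\Omega^\lk(\vec G)$ if and only if $m(y)\neq0$. So, if $Y\subset\Omega^\lk(\vec G)$, Lemma \ref{lem:fiber} shows that $V_Y\neq0$. Conversely, if $V_Y\neq0$, then Lemmas \ref{lem:algebra}(2) and \ref{lem:fiber} give a general point $y\in Y$ with $m(y)\neq0$. By Theorem \ref{thm:linked}, all of $Y$ lies in $\Omega^\lk(\vec G)$.
\end{proof}

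\begin{remark}\label{rem:product}
Theorem \ref{thm:linked} needs Assumption \ref{ass}: for $\bH=\bG$ the linked points form the diagonal. The description of the center extends, however, to every subgroup $\bH$ of a semisimple group $\bG$ that is simply connected or adjoint. In that case $\bG=\bN\times\bG'$ and $\bH=\bN\times\bH'$, where $\bN$ is the product of the simple factors contained in $\bH$, and $\bH'\subset\bG'$ satisfies Assumption \ref{ass}. The linked set is $\Omega(N)\times\Omega^\lk(H',G')$, with $\Omega(N)$ embedded diagonally. Each of its components $\Omega^{\mathfrak n}\times Y$ is normal and maps onto a component of $\Omega(H)$ and onto one of $\Omega(G)$. The corresponding summand $e_{\mathfrak n}\CH(N)\otimes\CH_Y$ of $\CH(G)$ is torsionless, by Theorem \ref{thm:torsionless} for the chains $(\bN)$ and $(\bH'\subset\bG')$. So Lemma \ref{lem:algebra} applies as before, and $\CZ(\CC(H,G))$ is again the ring of regular functions on the linked set. For other $\bG$ we do not treat pairs that violate Assumption \ref{ass}.
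\end{remark}

\subsection{Criterion for the Bernstein centers to generate the commutant}
\begin{proposition}\label{prop:mult}
Let $Y$ be a component of $\Omega^\lk(\vec G)$.
\begin{enumerate}
\item Suppose that $m(y)$ is bounded on a Zariski dense set of general points. Then it equals a constant $m_Y$ on a dense open set, and $\CC_Y$ is a finite module of rank $m_Y^2$ over its center.
\item $\CC_Y=\CO(Y)$ if and only if $m(y)\le1$ on a Zariski dense set of general points.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $m$ be the number attached to $V_Y$ in Lemma \ref{lem:algebra}. By part (2) of that lemma and Lemma \ref{lem:fiber}, any bound for $m(y)$ on a dense set is a bound for $m$. If $m$ is finite, then $V_Y$ is a finite module of rank $mn$, so $m(y)=m$ on a dense open set. Both statements now follow from parts (3) and (4) of Lemma \ref{lem:algebra}.
\end{proof}

The relation between multiplicity one and commutativity of endomorphism algebras of this kind is studied in \cite{Hen21}. The point here is that Theorem \ref{thm:center} identifies the algebra.

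\section{Gelfand--Tsetlin algebras of classical groups}\label{sec:GT}
Let $1=\bG_0\subset\bG_1\subset\dots\subset\bG_n$ be one of the following chains:
\begin{enumerate}
\item[(a)] $\bG_k=\GL_k$, embedded in the upper left corner;
\item[(b)] $\bG_k=\mathrm U(W_k)$ or $\bG_k=\SO(W_k)$, where $W_0\subset\dots\subset W_n$ is a flag of nondegenerate hermitian or quadratic spaces with $\dim W_k=k$, and $F$ has characteristic different from $2$.
\end{enumerate}
No nontrivial connected normal subgroup of $\bG_{k+1}$ lies in $\bG_k$. So Assumption \ref{ass} holds and the tori $\bA_k$ are trivial. We use the multiplicity one theorem: for irreducible smooth representations $\pi$ of $G_{k+1}$ and $\tau$ of $G_k$,
\begin{equation}\label{eq:multone}
\dim\Hom_{G_k}(\pi,\tau)\le1.
\end{equation}
This is proved in \cite{AGRS10,Wa12} in characteristic zero and in \cite{AAG12,Mez23} in positive characteristic.

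\subsection{Maximal commutativity}
\begin{definition}
The \emph{Gelfand--Tsetlin algebra} of $G_n$ is the image in $\widehat\CH(G_n)$ of the completed tensor product $\CO(\Omega(G_1)\times\dots\times\Omega(G_n))$ of the Bernstein centers.
\end{definition}

\begin{theorem}\label{thm:GT}
For the chains \textup{(a)} and \textup{(b)}, the following hold.
\begin{enumerate}
\item $\CC(G_{n-1},G_n)=\CO(\Omega^\lk(G_{n-1},G_n))$.
\item The Gelfand--Tsetlin algebra is isomorphic to $\CO(\Omega^\lk(G_1,\dots,G_n))$, and it is a maximal commutative subalgebra of $\widehat\CH(G_n)$.
\item In case \textup{(a)} every point is linked. Thus the Gelfand--Tsetlin algebra of $\GL_n(F)$ is the product of the rings $\fkZ^{\fks_1}\otimes\dots\otimes\fkZ^{\fks_n}$ over all sequences of inertial classes $\fks_k$ of $\GL_k(F)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{eq:multone}, we have $m(y)\le1$ for each of the chains $\vec\bG=(\bG_k\subset\dots\subset\bG_n)$. Theorem \ref{thm:center} and Proposition \ref{prop:mult} give $\CC(\vec G)=\CO(\Omega^\lk(\vec G))$. For $k=n-1$ this is (1). For $k=0$, the algebra $\CC(\vec G)$ is the commutant of the Gelfand--Tsetlin algebra in $\widehat\CH(G_n)$, and the trivial group imposes no linking condition. So the Gelfand--Tsetlin algebra is its own commutant, which gives (2).

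Every Bernstein block of a general linear group contains an irreducible generic representation. Let $\pi$ be one in a block $\fks$ of $\GL_{k+1}(F)$. The bottom step of its Bernstein--Zelevinsky filtration \cite[\S3.5]{BZ77} restricts to the Gelfand--Graev representation of $\GL_k(F)$. That representation has every irreducible generic representation as a quotient. Hence $e_\fkt\pi\neq0$ for every $\fkt$, and (3) follows from Theorem \ref{thm:linked}.
\end{proof}

\subsection{An example where flatness fails}\label{sec:example}
Take $G=\GL_2(F)$ and $H=\GL_1(F)$. Let $y$ be the pair of cuspidal supports of the two trivial representations, and $Y$ its component. Let $\mathfrak o$ be the ring of integers of $F$. In Section \ref{sec:main} we may take $K_1=\mathfrak o^\times$, and for $K$ the Iwahori subgroup that stabilizes $\mathfrak o\subset\mathbb P^1(F)$. Then $n=2$. By \eqref{eq:multone} and the proof of Proposition \ref{prop:mult}, $V_Y$ is a finite $\CO(Y)$-module of rank $2$.

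Let $\pi$ be the principal series representation $C^\infty(\mathbb P^1(F))$, which contains the trivial representation. Evaluation at $0$ and evaluation at $\infty$ are $H$-invariant forms on $\pi$. So, for $v\in\pi^K$ and $z\in\{0,\infty\}$, the map $f\mapsto(\pi(f)v)(z)$ is a linear form on $V_Y/\fkm_yV_Y$. Taking $v=1$ and $v=1_{\mathfrak o}$, we get the integrals of $f$ against the three functions
\[1,\qquad g\longmapsto1_{\mathfrak o}(g^{-1}\cdot0),\qquad g\longmapsto1_{\mathfrak o}(g^{-1}\cdot\infty).\]
These are linearly independent, because $G$ is doubly transitive on $\mathbb P^1(F)$. Hence $\dim V_Y/\fkm_yV_Y\ge3$, and $V_Y$ is not locally free. Since $V_Y$ is a direct summand of $\CH(G)$, the Hecke algebra of $\GL_2(F)$ is not flat over its Gelfand--Tsetlin algebra. In particular, ``torsionless'' cannot be replaced by ``projective'' in Theorem \ref{thm:torsionless}.

\begin{thebibliography}{AGRS10}
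\bibitem[AAG12]{AAG12} A. Aizenbud, N. Avni and D. Gourevitch, \emph{Spherical pairs over close local fields}, Comment. Math. Helv. \textbf{87} (2012), 929--962.
\bibitem[AGRS10]{AGRS10} A. Aizenbud, D. Gourevitch, S. Rallis and G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. \textbf{172} (2010), 1407--1434.
\bibitem[BD84]{BD84} J. Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 1--32.
\bibitem[BZ77]{BZ77} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.
\bibitem[BH03]{BH03} C. J. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. \textbf{125} (2003), 513--547.
\bibitem[BK98]{BK98} C. J. Bushnell and P. C. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998), 582--634.
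\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
\bibitem[DHS21]{DHS21} P. Delorme, P. Harinck and Y. Sakellaridis, \emph{Paley--Wiener theorems for a $p$-adic spherical variety}, Mem. Amer. Math. Soc. \textbf{269} (2021).
\bibitem[ES69]{ES69} S. Eilenberg and M. P. Sch\"utzenberger, \emph{Rational sets in commutative monoids}, J. Algebra \textbf{13} (1969), 173--191.
\bibitem[Fin21]{Fin21} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021), 303--346.
\bibitem[FO10]{FO10} V. Futorny and S. Ovsienko, \emph{Galois orders in skew monoid rings}, J. Algebra \textbf{324} (2010), 598--630.
\bibitem[HR08]{HR08} T. Haines and M. Rapoport, \emph{On parahoric subgroups}, Adv. Math. \textbf{219} (2008), 188--198.
\bibitem[Hen21]{Hen21} Y. I. Hendel, \emph{On twisted Gelfand pairs through commutativity of a Hecke algebra}, Int. Math. Res. Not. (2021).
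\bibitem[II10]{II10} A. Ichino and T. Ikeda, \emph{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. \textbf{19} (2010), 1378--1425.
\bibitem[KY17]{KY17} J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, in: Representation theory, number theory, and invariant theory, Progr. Math. \textbf{323}, 2017, 337--357.
\bibitem[Kn90]{Kn90} F. Knop, \emph{Der Zentralisator einer Liealgebra in einer einh\"ullenden Algebra}, J. Reine Angew. Math. \textbf{406} (1990), 5--9.
\bibitem[Kn94]{Kn94} F. Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. \textbf{140} (1994), 253--288.
\bibitem[Mez23]{Mez23} D. Mezer, \emph{Multiplicity one theorems over positive characteristic}, Canad. J. Math. \textbf{75} (2023).
\bibitem[MW12]{MW12} C. M{\oe}glin and J.-L. Waldspurger, \emph{La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque \textbf{347} (2012), 167--216.
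\bibitem[Ov03]{Ov03} S. Ovsienko, \emph{Strongly nilpotent matrices and Gelfand--Zetlin modules}, Linear Algebra Appl. \textbf{365} (2003), 349--367.
\bibitem[Ren10]{Ren10} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es \textbf{17}, Soc. Math. France, 2010.
\bibitem[Sak08]{Sak08} Y. Sakellaridis, \emph{On the unramified spectrum of spherical varieties over $p$-adic fields}, Compos. Math. \textbf{144} (2008), 978--1016.
\bibitem[SV17]{SV17} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).
\bibitem[Ti79]{Ti79} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, 1979, 29--69.
\bibitem[Typ]{Types} \emph{Types for reductive $p$-adic groups}, preprint, arXiv:2612.43284.
\bibitem[Wa03]{Wa03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.
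\bibitem[Wa12]{Wa12} J.-L. Waldspurger, \emph{Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}, Ast\'erisque \textbf{346} (2012), 313--318.
\end{thebibliography}
\end{document}
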